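\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On logarithmic growth and concentration of the critical norm\\ for the intercritical inhomogeneous NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study finite time blow-up for $i\partial_tu+\Delta u+|x|^{-b}|u|^{2\sigma}u=0$ in $\R^N$, for $N\ge1$, $0<b<\min\{2,N\}$ and every intercritical power $\sigma$, without symmetry or decay assumptions. We prove that $\|u(t)\|_{L^{\sigma_c}}^{\sigma_c}$ and $\|u(t)\|_{\dot H^{s_c}}^2$ are at least $c|\log(T^*-t)|$ at all times near the blow-up time $T^*$. These are the self-similar rates. They follow from a concentration estimate that needs no bound on the critical norm. We also show that nonzero solutions with nonpositive energy blow up in finite time, including when $b=0$. The main tool is a lower bound for time averages of the local energy in regions of small mass.
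\end{abstract}

\section{Introduction}
This paper concerns the initial value problem for the focusing inhomogeneous nonlinear Schr\"odinger (INLS) equation
\begin{equation}\label{INLS}
i\partial_tu+\Delta u+|x|^{-b}|u|^{2\sigma}u=0,\qquad u(x,0)=u_0(x),\qquad x\in\R^N,
\end{equation}
in the intercritical regime
\begin{equation}\label{range}
N\ge1,\qquad 0<b<\min\{2,N\},\qquad \tfrac{2-b}{N}<\sigma<\tfrac{2-b}{N-2}\quad\left(\tfrac{2-b}{N}<\sigma<\infty\text{ if }N=1,2\right).
\end{equation}
The flow conserves the energy
$$E=\frac12\int|\nabla u|^2\,dx-\frac1{2\sigma+2}\int|x|^{-b}|u|^{2\sigma+2}\,dx.$$
The scaling $u\mapsto R^{\frac{2-b}{2\sigma}}u(Rx,R^2t)$ preserves the equation and the norms of $\dot H^{s_c}\subset L^{\sigma_c}$, where
$$s_c=\frac N2-\frac{2-b}{2\sigma}\in(0,1),\qquad\sigma_c=\frac{2N\sigma}{2-b}.$$

Local well-posedness in $H^1$ is due to Genoud and Stuart \cite{GS}. Cardoso, Farah and Guzm\'an \cite{CFG} proved it in $\dot H^{s_c}\cap\dot H^1$ for $N\ge3$ and $b<\min\{N/2,2\}$. By a \emph{solution} we mean one that is continuous in time with values in $\dot H^{s_c}\cap\dot H^1$, conserves the energy and obeys the usual local conservation laws, recalled in Section \ref{sec2}. We say that it \emph{blows up} at $T^*<\infty$ if $\limsup_{t\to T^*}\|\nabla u(t)\|_{L^2}=\infty$. This covers the maximal solutions with finite lifespan of both theories (see Remark \ref{alt}).

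The concentration theorem of \cite{CFG} deals with blow-up solutions that are bounded in $\dot H^{s_c}$. It states that
$$\liminf_{t\to T^*}\int_{|x|\le\lambda(t)}|u|^{\sigma_c}\,dx\ge\|V\|_{L^{\sigma_c}}^{\sigma_c}\qquad\text{whenever}\quad\lambda(t)\|\nabla u(t)\|_{L^2}^{\frac1{1-s_c}}\to\infty,$$
where $V$ is a ground state. For the radial NLS equation ($b=0$), Merle and Rapha\"el \cite{MR} had shown that the critical norm is in fact at least $|\log(T^*-t)|^{\kappa}$ for some $\kappa>0$. Cardoso and Farah adapted their argument to radial solutions of \eqref{INLS} in \cite{CF1}, and removed the symmetry in \cite{CF2}. The result of \cite{CF2}, the strongest we know of, requires $N\ge3$, $b<\min\{N/2,2\}$ and
\begin{equation}\label{old}
\sigma<2/N.
\end{equation}
Its exponent $\kappa$ is unspecified, and for data outside $H^1$ it assumes a lower bound on $\|\nabla u(t)\|_{L^2}$. Condition \eqref{old} makes the equation mass-subcritical away from the origin. It excludes, for instance, the cubic equation in $\R^3$.

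Our main result removes these restrictions and gives explicit exponents.

\begin{thm}\label{main}
Assume \eqref{range}. There are $c,C,\gamma>0$, depending only on $N,\sigma,b$, with the following property. Let $u$ be a solution on $[0,T^*)$ that blows up at $T^*$, and put
$$\lambda_*(t)=\min\Big\{\sqrt{T^*-t},\ \|\nabla u(t)\|_{L^2}^{-\frac1{1-s_c}}\Big\}.$$
Then there is $\lambda_0=\lambda_0(T^*,E)>0$ such that, for all $t\in[T^*/2,T^*)$ and $0<\lambda\le\lambda_0$,
\begin{equation}\label{conc}
\int\min\Big\{1,\frac{\lambda}{|x|}\Big\}^{\gamma}|u(x,t)|^{\sigma_c}\,dx\ge c\log\frac{\lambda}{\lambda_*(t)}-C,
\qquad
\|u(t)\|_{\dot H^{s_c}}^2\ge c\log\frac{\lambda}{\lambda_*(t)}-C.
\end{equation}
\end{thm}

For every window $\lambda(t)$ allowed in \cite{CFG}, the weighted integral in \eqref{conc} therefore tends to infinity. Moreover, no blow-up solution is bounded in $\dot H^{s_c}$ or $L^{\sigma_c}$, even along a sequence of times tending to $T^*$.

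\begin{coro}\label{rates}
In the setting of Theorem \ref{main}, for all $t$ close to $T^*$,
\begin{equation}\label{lograte}
\|u(t)\|_{L^{\sigma_c}}\ge c\,|\log(T^*-t)|^{1/\sigma_c},\qquad\|u(t)\|_{\dot H^{s_c}}\ge c\,|\log(T^*-t)|^{1/2}.
\end{equation}
Given $0<\alpha<\frac12$, at each $t$ close to $T^*$ either $\|u(t)\|_{L^{\sigma_c}}^{\sigma_c}\ge(T^*-t)^{-\gamma(1-2\alpha)/4}$ or
$$\int_{|x|\le(T^*-t)^\alpha}|u(x,t)|^{\sigma_c}\,dx\ge c(1-2\alpha)|\log(T^*-t)|.$$
\end{coro}

\begin{rem}
The rates \eqref{lograte} are those of a self-similar singularity, for which $|u|\sim|x|^{-(2-b)/2\sigma}$ on $\sqrt{T^*-t}\le|x|\le1$. Such solutions are known for $b=0$ and small $s_c$ \cite{MRS}. We do not construct them for $b>0$, so the optimality of \eqref{lograte} is expected but not proved here.
\end{rem}

The same argument settles finite time blow-up for nonpositive energy.

\begin{thm}\label{negative}
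Assume \eqref{range}, with $b=0$ also allowed. A nonzero solution with $E\le0$ cannot be defined on $[0,\infty)$.
\end{thm}

For $b>0$ and general data this was known essentially under \eqref{old}; see Bai and Li \cite{BL} and \cite{CF2}. For $b=0$ it was recently proved by Yang \cite{Y} for the cubic equation in $\R^3$, and by Liu and Yang \cite{LY} for $N\ge2$ and $s_c\le\frac12$. Those two papers also treat positive energies below the ground state. To our knowledge the range $\frac12<s_c<1$ was open.

As in \cite{MR}, we use a localized virial identity backwards in time. The difficulty is that, beyond \eqref{old}, a small amount of mass can carry a large negative energy far from the origin. Proposition \ref{local} shows that it cannot do so on average in time. For $(N-1)\sigma\le2$ we prove this by localizing the projection and averaging method of \cite{Y,LY}. For $(N-1)\sigma>2$ that method does not apply, and we use an extremal argument over space-time boxes, which is the main new ingredient. It is inspired by the principle that the rank of a divergence-free matrix measure bounds its dimension from below, due to De Philippis and Rindler \cite{DR} and Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}. The exponents in \eqref{lograte} come from counting the dyadic scales at which $u(t)$ is small.

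Section \ref{sec2} contains notation and two elementary lemmas. The local virial estimates are proved in Section \ref{sec3}, and Section \ref{sec4} turns them into a bound on the gradient. Theorem \ref{main} and Corollary \ref{rates} are proved in Section \ref{sec5}, and Theorem \ref{negative} in Section \ref{sec6}.

\section{Notation and Preliminaries}\label{sec2}
In Sections \ref{sec2}--\ref{sec4} we allow $b=0$. Constants $c,C$ depend on $N,\sigma,b$, and subscripts indicate further dependence. We write $B_r=B(0,r)$ and
$$d=N-\frac2\sigma=2s_c-\frac b\sigma<2,\qquad
k=\begin{cases}N+b/\sigma,&d\le0,\\N,&0<d\le1,\\N-1,&1<d<2.\end{cases}$$
In all cases $N-d<k\le N+b/\sigma$.

For a solution of $i\partial_tu+\Delta u+a(x)|u|^{2\sigma}u=0$ with $a>0$, set
\begin{gather*}
\rho=|u|^2,\qquad q=2\bar u\nabla u=\nabla\rho+iJ,\qquad S=4\re(\nabla u\otimes\nabla\bar u),\qquad e=\tr S,\\
p=\tfrac{2\sigma}{\sigma+1}a|u|^{2\sigma+2},\qquad p_h=p\,\mathbf 1_{\{|u|>h\}},\qquad\nu=e+p.
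\end{gather*}
Note that $|q|^2=\rho e$. Where $a$ is smooth, the local conservation laws read
\begin{equation}\label{laws}
\partial_t\rho+\dv J=0,\qquad\partial_tJ+\dv(S-pI)=\nabla\Delta\rho+\sigma^{-1}p\nabla\log a
\end{equation}
in the sense of distributions. They give the virial identity
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int\phi\rho=\int\nabla^2\phi:(S-pI)+\int\nabla\Delta\phi\cdot\nabla\rho+\frac1\sigma\int p\,\nabla\phi\cdot\nabla\log a .
\end{equation}
For $a=|x|^{-b}$ we also use \eqref{virial} with $\phi\in C_c^\infty$ equal to $|x|^2/2$ near the origin. These identities are part of our notion of solution. For the solutions of \cite{GS,CFG} they are standard and follow by regularization; see \cite[Section 6.5]{Caz} and \cite{BL,CF2}. For \eqref{INLS} we put $\K(t)=\int\nu\,dx$. Conservation of energy then reads
\begin{equation}\label{energy}
8E=\int e-(N-d)\int p,\qquad\K=8E+(N-d+1)\int p .
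\end{equation}

\begin{rem}\label{alt}
Pairing \eqref{INLS} with $\varphi(x/R)(u-u_0)$, where $\varphi$ is a cutoff, and letting $R\to\infty$ gives $\|u(t)-u_0\|_{L^2}^2\le C\int_0^t(\K(s)+\K(0))\,ds$. So a bound for $\|\nabla u\|_{L^2}$ on a finite interval implies one for $\|u\|_{\dot H^{s_c}}$. The blow-up alternative of \cite{CFG} therefore yields blow-up in our sense.
\end{rem}

A \emph{local solution} is a function $u\in C([0,T];H^1(B_4))$ satisfying \eqref{laws} in $B_4\times(0,T)$, with $a$ smooth, $\frac14\le a\le4$ and $|\nabla a|\le1$. For $F\subset B_4$ we define
$$\M(F)=\sup_{0\le t\le T}\int_F\rho\,dx,\qquad\A(F)=\int_0^T(T-t)\int_F\nu\,dx\,dt.$$
If $r\le1$ and $B(x_0,4r)\subset B_4$, then $r^{1/\sigma}u(x_0+rx,r^2t)$ is again a local solution. This rescaling multiplies $\M$ by $r^{-d}$ and $\A$ by $r^{-d-2}$.

\begin{lemma}\label{trunc}
Let $\Omega$ be a ball or cube of size $\ell$, let $f\in H^1(\Omega)$, $h>0$, $H>1$, and put $c_1=\frac2{N+2}$. If $\kappa=h^{-2}\ell^{-N}\int_\Omega|f|^2$ is less than a small dimensional constant, then
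$$\int_{\Omega\cap\{h<|f|\le Hh\}}|f|^{2\sigma+2}\le C_H\,h^{2\sigma}\ell^2\kappa^{c_1}\int_{\Omega\cap\{h/2<|f|<h\}}|\nabla f|^2 .$$
For $h=\ell^{-1/\sigma}$ one has $h^{2\sigma}\ell^2=1$ and $\kappa=\ell^{-d}\int_\Omega|f|^2$.
\end{lemma}
\begin{proof}
By scaling let $h=\ell=1$. The function $g=\min\{(|f|-\frac12)_+,\frac12\}$ vanishes outside a set of measure at most $4\kappa\le|\Omega|/2$. The H\"older and Sobolev--Poincar\'e inequalities give
$$|\{|f|>1\}|\le4\|g\|_{L^2}^2\le C\kappa^{c_1}\|g\|^2_{L^{2+4/N}}\le C\kappa^{c_1}\|\nabla g\|_{L^2}^2.\qedhere$$
\end{proof}

\begin{lemma}\label{mass}
For a local solution with $T\le1$,
\begin{equation}\label{mass1}
\M(B_2)\le C\int_{B_4}\rho(0)+C\A(B_4).
\end{equation}
Moreover, for $x\in B_1$ and $0<r\le\kappa\le\frac12$,
\begin{equation}\label{mass2}
\M(B(x,r))\le C\int_{B(x,2r)}\rho(0)+C\kappa^N\M(B(x,r/\kappa))+C_\kappa r^{-2}\A(B(x,r/\kappa)).
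\end{equation}
\end{lemma}
\begin{proof}
Let $B(x,2r)\subset B_4$, and let $\varphi$ be the sixth power of a standard cutoff equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. Put $f=\int\varphi\rho$, $n=\int_{B(x,2r)}\nu$ and $A=r^{-2}\A(B(x,2r))$. By \eqref{laws} and \eqref{virial},
$$|f'|\le Cr^{-1}\sqrt{fn},\qquad|f''|\le Cr^{-2}n+Cr^{-3}\sqrt{fn}.$$
Fix $t$ and let $s=\min\{t,r^2\}$. Integrating $f''$ against the tent function of $[t-s,t]$ gives $f(t)\le2f(t-s/2)+CA+C\sqrt{A\sup f}$. The bound for $f'$ gives $f(t-s/2)\le2f(t')+CA$ for every $t'\in[t-s,t-s/2]$. Hence
$$f(t)\le4f(t')+\tfrac12\sup f+CA.$$
If $s=t$, take $t'=0$. This proves \eqref{mass1}, for which $r=2$. If $s=r^2$, choose $t'$ with $\int_{B(x,r/\kappa)}e(t')\le4r^{-4}\A(B(x,r/\kappa))$. Poincar\'e's inequality gives $f(t')\le C\kappa^N\int_{B(x,r/\kappa)}\rho(t')+C_\kappa r^2\int_{B(x,r/\kappa)}e(t')$. Taking the supremum in $t$ yields \eqref{mass2}.
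\end{proof}

\section{Local virial estimates}\label{sec3}
In this section $\chi\in C_c^\infty(B_1)$ satisfies $0\le\chi\le1$, and
$$\zeta(t)=\min\{t,\theta(T-t)\},\qquad0<\theta\le1 .$$
Constants may depend on a bound for $\|\chi\|_{C^4}$, but not on $T$ or $\theta$. With $t_1=\theta T/(1+\theta)$,
\begin{equation}\label{tent}
\int_0^T\zeta V''\,dt=V(0)-(1+\theta)V(t_1)+\theta V(T).
\end{equation}

\begin{prop}\label{local}
Let $0<d<2$. For every $\eta>0$ there is $\ep_1>0$ such that every local solution with $\M(B_4)+\A(B_4)\le\ep\le\ep_1$ satisfies
$$\iint\zeta\chi\,(k\,p_1-e)\,dx\,dt\le\eta\ep .$$
\end{prop}
It suffices to prove this with $C\eta$ in place of $\eta$. We shall use that $\iint_{B_4}\zeta\nu\le\ep$.

\subsection{The case $0<d\le1$}
The construction below is a variant of that in \cite{Y,LY}, to which the averaging in $\lambda$ and the estimate \eqref{fisher} are due. Let $0<\lambda_1\le\eta$, to be fixed in Step 3. Choose $\lambda_0<\lambda_1$ and $0\le\omega\in C_c^\infty(\lambda_0,\lambda_1)$ with $\int\omega=1$ and $\lambda\omega+\lambda^2|\omega'|\le\eta$.

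\textbf{Step 1. A concave functional.} Let $f\ge0$ be compactly supported, with $\sqrt f\in H^1(\R)$ and $\int f\le\ep$. For $y_-<y<y_+$ let $G(y,\cdot)$ be the Dirichlet Green function of $-\partial^2$ on $(y_-,y_+)$. It is a tent with its peak at $y$. Taking suprema over $y_\pm$, define
$$\Lambda(y)=\sup\frac{\int Gf}{\int G}\ge f(y),\qquad W_\lambda(y)=\sup\int G(f-\lambda)\ge0,\qquad V(f)=-\iint W_\lambda(y)\,\omega(\lambda)\,dy\,d\lambda .$$
If $F''=\lambda-f$, then $W_\lambda$ is $F$ minus its convex envelope. So $W_\lambda\in C^{1,1}$ and $W_\lambda''=(\lambda-f)\mathbf 1_{O_\lambda}$, where $O_\lambda=\{W_\lambda>0\}=\{\Lambda>\lambda\}$. On a component $(y_-,y_+)$ of $O_\lambda$, the supremum defining $W_\lambda$ is attained at these endpoints. The mean of $f$ there is $\lambda$, so $y_+-y_-\le\ep/\lambda$.

Put $\phi_\lambda=\frac12(y-y_-)(y-y_+)$ on each component, $\phi_\lambda=0$ elsewhere, and $\Phi=\int\phi_\lambda\omega\,d\lambda$. Using the same intervals as competitors for another density $\tilde f$, we get
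\begin{equation}\label{support}
V(\tilde f)\le V(f)+\int\Phi(\tilde f-f),\qquad\|\Phi\|_\infty+\|\Phi'\|_\infty\le C\ep/\lambda_0,\qquad|V(f)|\le C\ep^2/\lambda_0
\end{equation}
for small $\ep$. The function $\lambda\mapsto W_\lambda(y)$ is convex with subgradient $\phi_\lambda(y)$. Hence $\Phi=-\int W_\lambda\omega'\,d\lambda$, and
$$\Phi''=\int_0^\Lambda\omega\,d\lambda-(\Lambda-f)\,\omega(\Lambda).$$
In particular $-\eta\le\Phi''\le1$, and $\Phi''=1$ where $f\ge\lambda_1$.

\textbf{Step 2. The third derivative.} Let $h=|(\sqrt f)'|$ and let $Mh$ be its uncentered maximal function. For a tent of fixed shape, the $y$-derivative of $\int Gf/\int G$ is $2(A_+-A_-)/(y_+-y_-)$, where $A_\pm$ are the means of $f$ between $y$ and $y_\pm$. We have $A_\pm\le4\Lambda(y)$ and $|\sqrt{A_+}-\sqrt{A_-}|\le(y_+-y_-)Mh(y)$. Taking the supremum over shapes,
\begin{equation}\label{fisher}
|\Lambda'|\le C\sqrt\Lambda\,Mh .
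\end{equation}
Since $\Phi'''=\omega(\Lambda)f'-(\Lambda-f)\omega'(\Lambda)\Lambda'$, it follows that $\Phi'''\in L^2$ and $\|\sqrt f\,\Phi'''\|_{L^2}\le C\eta\|h\|_{L^2}$.

\textbf{Step 3. The virial inequality.} Write $x=(y,x')$ and take $f(y,t)=\int\chi\rho\,dx'$. Fix a time $s$, let $\Phi$ correspond to $f(\cdot,s)$, and put $n=\int_{B_1}\nu(s)$. Since $\sqrt\chi$ is Lipschitz, $\|h\|_{L^2}^2\le C(n+\ep)$. If $\Phi\not\equiv0$, then $\lambda_0\le\sup f\le2\sqrt\ep\|h\|_{L^2}$, which forces $\ep\le\eta^2n$ when $\ep$ is small.

By density, \eqref{virial} applies to $\phi=\Phi(y)\chi$, and $\int\phi\rho$ is $C^2$ in time. At time $s$, the term $\int\chi\Phi'''\partial_y\rho$ is at most $\|\sqrt f\Phi'''\|_{L^2}\sqrt n\le C\eta n$. The other terms containing $\nabla\rho$ are at most $C\sqrt{\ep n}\le C\eta n$. Using \eqref{support}, we obtain
$$\frac{d^2}{dt^2}\int\Phi\chi\rho\,\Big|_{t=s}\le\int\chi S_{11}-\int_{\{f\ge\lambda_1\}}\chi p+C\eta n .$$
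This also holds, trivially, if $\Phi\equiv0$.

It remains to consider the slices where $f<\lambda_1$. The region $\{\chi\le\eta\}$ contributes at most $\eta n$ to $\int\chi p_1$. If $N=1$, nothing else is left. If $N\ge2$, let $g=\min\{1,(2\chi/\eta-1)_+\}\,(|u|-\frac12)_+$. On these slices $\int g^2dx'\le2\lambda_1/\eta$, and $|\nabla g|^2\le C_\eta\nu$. Since $\sigma\le\frac2{N-1}$, the Gagliardo--Nirenberg inequality in $\R^{N-1}$ gives
$$\int_{\{\chi>\eta\}}p_1\,dx'\le C\int g^{2+\frac4{N-1}}dx'\le C_\eta\lambda_1^{\frac2{N-1}}\int_{\{\chi>0\}}\nu\,dx'.$$
We fix $\lambda_1$ so that the last constant is at most $\eta$.

By \eqref{support}, $V_1(t)=V(f(\cdot,t))$ is continuous, and at each $s$ it is touched from above by $\int\Phi\chi\rho$ plus a constant. It is therefore semiconcave, and
$$V_1''\le\int\chi(S_{11}-p_1)+C\eta\int_{B_1}\nu$$
in the sense of distributions. Add the corresponding inequalities for the $N$ coordinate directions and use \eqref{tent}. This gives $\iint\zeta\chi(Np_1-e)\le C\eta\ep+C\ep^2/\lambda_0$, which proves Proposition \ref{local} for $d\le1$. \qed

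\subsection{The case $1<d<2$}
Here $N\ge2$ and $k=N-1$. Fix $d'\in(d,2)$, and put $\delta_1=(2-d')/4$ and $\vartheta=1-d/d'$. Choose $\alpha>0$ small and then $\beta\in(0,\alpha)$ small, so that
\begin{equation}\label{expo}
\alpha<\tfrac18,\qquad\alpha\le\tfrac12c_1\vartheta,\qquad\alpha d'+2\beta<\min\{\tfrac12\delta_1,\ (2-3\delta_1)(\alpha-\beta)\}.
\end{equation}

A \emph{box} $Q$ is given by a center $(x_Q,t_Q)$ and two lengths $\ell,\tau$. We associate with it
$$w_Q=\Big(1-\frac{|t-t_Q|}\tau\Big)_+\prod_{i=1}^N\Big(1-\frac{|x_i-x_{Q,i}|}{\ell}\Big)_+,\qquad Q^*=\{|x-x_Q|_\infty<3\ell,\ |t-t_Q|<3\tau\},$$
and we require $\overline{Q^*}\subset B_4\times(0,T)$. For a density $F$ write $F[Q]=\iint w_QF$ and $F(Q^*)=\iint_{Q^*}F$. We only consider boxes with $\nu[Q]>0$, which is equivalent to $\rho[Q]>0$. Let $m$ be the supremum of the integral of $\rho$ over the time slices of $Q^*$. Given a parameter $r\in(0,1]$, define
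\begin{gather*}
\Theta=r^{d'-d}\ell^{-d'}m,\qquad D=\frac{\nu(Q^*)}{\nu[Q]},\qquad X=\frac{\tau\nu(Q^*)}{\ell^2m}+\frac{\tau^2}{\ell^4},\qquad Y=\min\Big\{\frac{\ell^2\rho(Q^*)}{\tau^2\nu[Q]},\frac{\ell^2}\tau\Big\},\\
\Psi=\Theta^\alpha\big(D^{1/2}+Y^{1/2}+X^\beta\big),\qquad G=\frac{k\,p_h[Q]-e[Q]}{\nu[Q]},\quad\text{where }h=\min\{\ell,r\}^{-1/\sigma}.
\end{gather*}
Observe that $D\ge1$, $G\le k$ and
\begin{equation}\label{XY}
X\le6D/Y+Y^{-2}.
\end{equation}

\begin{lemma}\label{box}
For every $\eta>0$ there is $L$ such that $G\le3\eta+L\Psi$ for all local solutions, all $r\in(0,1]$ and all boxes with $\ell\le1/L$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Subdivision.} Let $\lambda,\mu\le1$ be powers of $2$. The $(\lambda,\mu)$-children of $Q$ are the boxes $Q'$ with lengths $\lambda\ell,\mu\tau$ whose centers lie on the grid of this mesh through $(x_Q,t_Q)$ and satisfy $c_{Q'}:=w_Q(x_{Q'},t_{Q'})>0$. Then
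$$w_Q=\sum c_{Q'}w_{Q'},\qquad Q'^*\subset Q^*,\qquad\sum c_{Q'}\mathbf 1_{Q'^*}\le C\big(w_Q+\max\{\lambda,\mu\}\mathbf 1_{Q^*}\big).$$
Choose a child with probability $c_{Q'}\nu[Q']/\nu[Q]$, and mark its quantities with a prime. From the definitions,
\begin{equation}\label{zoom}
\begin{gathered}
m'\le m,\qquad\Theta'=\lambda^{-d'}\frac{m'}m\Theta,\qquad m'X'\le\max\Big\{\frac\mu{\lambda^2},\frac{\mu^2}{\lambda^4}\Big\}mX,\\
\EE D'\le C+C\max\{\lambda,\mu\}D,\qquad\EE Y'\le C(\lambda/\mu)^2Y .
\end{gathered}
\end{equation}
Since $\beta<\alpha$, it follows that $\EE\Psi'\le C_{\lambda,\mu}\Psi$.

Next define
$$P=\frac{\re\big(q[Q]\otimes\overline{q[Q]}\big)}{\rho[Q]},\qquad A=\frac{(S[Q],\,p[Q],\,P)}{\nu[Q]}.$$
By Cauchy--Schwarz, $0\le P\le S[Q]$ and $P\le\sum c_{Q'}P'$ as symmetric matrices. The first two components of $\EE A'$ equal those of $A$. Thus, in the Euclidean norm,
\begin{equation}\label{incr}
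|A|^2\le2,\qquad\EE|A'|^2\ge|A|^2+\EE|A'-A|^2 .
\end{equation}

We also claim that
\begin{equation}\label{release}
G-\EE G'\le C_\lambda\Psi\qquad\text{if }\Theta\le c_\lambda .
\end{equation}
If $\lambda\ell\ge r$, then $h'=h$ and the left side vanishes. Otherwise $\ell^{-1/\sigma}\le h\le h'=(\lambda\ell)^{-1/\sigma}$ and $\ell^{-d}m\le C_\lambda\Theta$. Lemma \ref{trunc} then bounds the left side by $C_\lambda\min\{1,\Theta^{c_1}D\}\le C_\lambda\Theta^{c_1/2}D^{1/2}\le C_\lambda\Psi$.

\textbf{Step 2. An extremal box.} Suppose the lemma fails. Then there are $L_n\to\infty$, local solutions $u_n$, parameters $r_n$ and boxes $Q_n^0$ with $\ell\le1/L_n$ and $G>3\eta+L_n\Psi$. Fix an integer $K$ with $(K-2)\beta>2\alpha$. Let $\mathcal F_n$ consist of $Q_n^0$ and all its descendants under subdivisions with $\lambda^K\le\mu\le1$. Only finitely many of these have $\ell$ above a given positive number.

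For fixed $n$, all boxes of $\mathcal F_n$ with small enough $\ell$ satisfy $G\le\Psi$. Indeed, by Sobolev's embedding $u_n(t)$ has mass at most $C_ns^{d'}$ in a cube of side $s$. The subcubes of $Q^*$ of side $s=2^{-i}\ell$ therefore carry mass at most $\min\{m,C_ns^{d'}\}\le C_nm^\vartheta s^d$. Apply Lemma \ref{trunc} to them at the level $s^{-1/\sigma}$ and sum over $i\ge0$. This gives
$$G\le\min\{k,C_nm^{c_1\vartheta}D\}\le C_nm^\alpha D^{1/2}\le C_n\ell^{\alpha d'}\Psi.$$

Consequently, for $1\le L\le L_n$, the function
$$Z_L=G+\eta|A|^2-L\Psi$$
attains its maximum $z_n(L)\in(3\eta,k+2\eta]$ on $\mathcal F_n$. As $z_n$ is nonincreasing, the pigeonhole principle provides $L\in[\sqrt{L_n},L_n]$ with $z_n(L/2)-z_n(L)\to0$. Let $Q$ maximize $Z_L$; from now on we omit the index $n$. Since $z_n(L/2)\ge z_n(L)+L\Psi/2$, we have
$$L\to\infty,\qquad L\Psi\to0,\qquad\Theta\to0,\qquad\ell\to0,\qquad G>\eta .$$
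For any fixed $(\lambda,\mu)$ with $\lambda^K\le\mu\le1$, maximality gives $Z_L\ge\EE Z_L'$. By \eqref{incr} and \eqref{release},
$$\eta\,\EE|A'-A|^2+L\Psi\le L\,\EE\Psi'+C_\lambda\Psi.$$
Hence, as $n\to\infty$,
\begin{equation}\label{key}
\EE|A'-A|^2\to0,\qquad\EE\Psi'\ge(1-o(1))\Psi .
\end{equation}

\textbf{Step 3. $D$, $X$ and $Y$ are bounded.} With $\mu=\lambda^{1/2}$, \eqref{zoom} gives
$$\EE\Psi'\le C\lambda^{-2\alpha}\Theta^\alpha\big(1+\lambda^{1/4}(D^{1/2}+Y^{1/2})+\lambda^{-3\beta}X^\beta\big).$$
With $\mu=\lambda^K$ it gives
$$\EE\Psi'\le C\lambda^{-2\alpha}\Theta^\alpha\big(1+\lambda^{1/2}D^{1/2}+\lambda^{1-K}Y^{1/2}+\lambda^{(K-2)\beta}X^\beta\big).$$
Fix a small $\lambda$ in each inequality and use \eqref{key}. We find $D+Y\le C(1+X^{2\beta})$ and $X^{2\beta}\le C(1+Y)$. In particular $D\le C(1+Y)$. If $Y\to\infty$ along a subsequence, then \eqref{XY} shows that $X$ is bounded there, and hence so is $Y$, a contradiction. So all three quantities are bounded.

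\textbf{Step 4. Passing to the limit.} Change variables so that $Q^*=(-3,3)^{N+1}$, and let $U=(-1,1)^{N+1}$. Multiply $\rho$ by $\ell^N/m$, multiply $q$ by $(\tau/\ell)\ell^N/m$, and multiply $S,p$ by $(\tau/\ell)^2\ell^N/m$. This leaves $A$ and $A'$ unchanged. With $\hbar=\tau/\ell^2$ we now have $q=\hbar\nabla\rho+iJ$ and
$$\partial_t\rho+\dv J=0,\qquad\partial_tJ+\dv(S-pI)=\hbar^2\nabla\Delta\rho+O(\ell p).$$
Each time slice of $\rho$ has mass at most $1$, and
$$X=\nu(Q^*)+\hbar^2,\qquad Y=\min\{\rho(Q^*)/\nu[Q],\,1/\hbar\}.$$

Along a subsequence, $\hbar$ converges, $A\to(\bar S,\bar p,\bar P)$, and all densities converge weakly to measures, which we denote by the same letters. The continuity equation and $|J|^2\le\rho\nu$ make the slices of $\rho$ weakly equicontinuous in time. So they converge weakly, uniformly in $t$, to measures $\rho_t$ of mass at most $1$.

Suppose that $\rho[Q]$ and $\nu[Q]$ have positive limits. Let $z_n=q[Q]/\rho[Q]\to z\in\mathbb C^N$. For fixed $\lambda=\mu$, \eqref{key} gives
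$$\sum c_{Q'}\frac{|q[Q']-z_n\rho[Q']|^2}{\rho[Q']}=\sum c_{Q'}\tr P'-\tr P\le C\nu[Q]\,\EE|A'-A|\to0 .$$
Hence $P'-\re(z\otimes\bar z)\rho[Q']\to0$ for each child. Every function in $C_c(U)$ is a uniform limit of linear combinations of the $w_{Q'}$ as $\lambda\to0$. Together with \eqref{key}, this yields in $U$
\begin{equation}\label{flat}
S=\bar S\nu,\qquad p=\bar p\nu,\qquad q=z\rho,\qquad\re(z\otimes\bar z)\rho=\bar P\nu .
\end{equation}

We show that, in any event, one of the following holds in $U$.
\begin{itemize}
\item[(a)] $\nabla\rho=\xi\rho$ for a constant $\xi\in\R^N$.
\item[(b)] $\nu[Q]$ has a positive limit, $\partial_t\rho+\xi\cdot\nabla\rho=0$ for a constant $\xi\in\R^N$, and $y\cdot\nabla\nu=0$ for all $y$ in a two-dimensional subspace $\Pi\subset\R^N$.
\end{itemize}
If $\rho[Q]\to0$, then $\rho=0$ in $U$. If $\nu[Q]\to0$, then $\nu(Q^*)\to0$ and $q=0$. This gives $\nabla\rho=0$ when $\lim\hbar>0$; when $\hbar\to0$, the boundedness of $Y$ gives $\rho=0$. In the remaining cases \eqref{flat} holds, and it gives (a) if $\lim\hbar>0$.

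Finally, suppose that \eqref{flat} holds and $\hbar\to0$. Then $z=i\xi$ and $J=\xi\rho$. So $\partial_t\rho+\xi\cdot\nabla\rho=0$ and $\partial_tJ=-\dv(\xi\otimes\xi\,\rho)=-\dv(\bar P\nu)$. The momentum equation becomes
$$\Sigma\nabla\nu=0,\qquad\Sigma=\bar S-\bar P-\bar pI .$$
Now $\bar S-\bar P\ge0$, and $G>\eta$ gives $\tr(\bar S-\bar P)\le(N-1)\bar p-\eta$. So $\bar p$ is an eigenvalue of $\bar S-\bar P$ of multiplicity at most $N-2$. The symmetric matrix $\Sigma$ thus has rank at least two, which gives (b).

\textbf{Step 5. Decay of the mass.} Take $\mu=\lambda$ small. We claim that, with $C$ independent of $\lambda$,
\begin{equation}\label{decay}
\limsup_{n\to\infty}\mathbb P\big(m'>\lambda^{2-3\delta_1}m\big)\le C\lambda^{\delta_1}.
\end{equation}
Children centered within $2\lambda^{\delta_1}$ of $\partial U$ have $c_{Q'}\le C\lambda^{\delta_1}$, so their total probability is at most $C\lambda^{\delta_1}D$. For the other children, $Q'^*$ lies in the set $U'$ of points of $U$ at distance more than $\lambda^{\delta_1}$ from $\partial U$.

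In case (a), the measures $\rho_t$ have uniformly bounded densities on $(-1,1)^N$. So $\limsup m'/m\le C\lambda^N\le C\lambda^2$ for these children, and \eqref{decay} follows.

In case (b), $\rho_t$ moves with constant velocity. So $\limsup m'/m\le\rho_t(B(x,C\lambda))$ for every $(x,t)$ in the support of $w_{Q'}$. The contribution of these children to $\limsup\EE(m'/m)$ is therefore at most
$$C\int_{U'}\rho_t(B(x,C\lambda))\,d\nu\le C\int_U\rho_t(B(x-y,C\lambda))\,d\nu\qquad\text{for all }y\in\Pi,\ |y|\le\tfrac12\lambda^{\delta_1},$$
by the invariance of $\nu$. Averaging over $y$ in this disc bounds it by $C(\lambda/\lambda^{\delta_1})^2$. Markov's inequality now gives \eqref{decay}.

By \eqref{zoom} and Step 3, $\EE D'+\EE Y'\le C$ and $m'X'\le C\lambda^{-2}m$. Using Cauchy--Schwarz and \eqref{decay}, for large $n$ we get
\begin{align*}
\EE\Psi'&\le C\lambda^{-\alpha d'-2\beta}\Theta^\alpha\,\EE\big[(m'/m)^{\alpha-\beta}(1+D'^{1/2}+Y'^{1/2})\big]\\
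&\le C\lambda^{-\alpha d'-2\beta}\big(\lambda^{(2-3\delta_1)(\alpha-\beta)}+\lambda^{\delta_1/2}\big)\Psi .
\end{align*}
By \eqref{expo} this is at most $\Psi/2$ for small $\lambda$, contradicting \eqref{key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for $d>1$]
Take $L$ from Lemma \ref{box} and a small $\kappa\le\min\{\eta,1/L\}$. Let $(\psi_j)$ be a Whitney partition of unity of $(0,T)$, subordinate to intervals $I_j$ whose lengths $|I_j|\le1$ are comparable to $\min\{1,\operatorname{dist}(2I_j,\{0,T\})\}$. The intervals $2I_j$ have bounded overlap, and on $2I_j$ the function $\zeta$ is comparable to a constant $\zeta_j$. Call $I_j$ \emph{short} if it lies within distance $1$ of $\{0,T\}$. For short intervals $\zeta_j\le C|I_j|$, and boundedly many of them have a given dyadic size. The others have $|I_j|\ge c$.

Interpolate $\psi_j\zeta\chi$ by the functions $w_Q$ on a grid with $\ell=\kappa$ and $\tau=\kappa^2|I_j|$. The coefficients lie in $[0,C\zeta_j]$, and the error is at most $C\kappa\zeta_j\mathbf 1_{B_2\times2I_j}$. Apply Lemma \ref{box} to these boxes with $r=\sqrt\tau$, so that $h=h_j:=\tau^{-1/2\sigma}$. Since $m\le\ep$ and $mX\le C_\kappa\ep$,
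$$\Psi\nu[Q]\le C_\kappa\big(\ep|I_j|^{(d'-d)/2}\big)^\alpha\big(\nu(Q^*)+Y\nu[Q]\big).$$
For short intervals $Y\nu[Q]\le C_\kappa\ep/|I_j|$, and for the others $Y\le C_\kappa$. Summing over $Q$ and $j$,
$$\sum_j\iint\psi_j\zeta\chi(kp_{h_j}-e)\le C\eta\ep+C_\kappa L\ep^{1+\alpha}.$$

It remains to replace $p_{h_j}$ by $p_1$. When $|I_j|\le\eta\kappa^2$ we use $p_1-p_{h_j}\le C\rho/\tau$. These intervals contribute at most $C\kappa^{-2}\ep\sum|I_j|\le C\eta\ep$. For the others $h_j\le C_{\eta,\kappa}$, and by Lemma \ref{trunc} they contribute at most $C_{\eta,\kappa}\ep^{1+c_1}$. Taking $\ep$ small finishes the proof.
\end{proof}

\subsection{A summable error term}
We shall add the local estimates over infinitely many balls, so the error $\eta\ep$ must be improved. We use a covering argument in the spirit of \cite{CKN}.

\begin{prop}\label{summable}
Let $d<2$. For every $\eta>0$ there is $\ep_2>0$ such that every local solution with $T\le1$ and $\|u(0)\|_{L^{\sigma_c}(B_4)}^2+\A(B_4)\le\ep_2$ satisfies
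$$\iint\zeta\chi(kp-e)\le\eta\A(B_4)+C\Big(\int_{B_4}\rho(0)\Big)^{1+\sigma}.$$
\end{prop}
\begin{proof}
Write $\ep=\ep_2$ and $m=\M(B_2)$. By \eqref{mass1}, $m\le C\ep$, and it suffices to prove the estimate with error $C\eta\A(B_4)+Cm^{1+\sigma}$. If $d\le0$, that is $N\sigma\le2$, this follows from the Gagliardo--Nirenberg inequality $\int_{B_1}p\le Cm^\sigma(\int_{B_1}e+m)$. So let $d>0$.

For $x\in\operatorname{supp}\chi$ let $r(x)$ be the supremum of the $r\le1$ for which $\A(B(x,r))>\ep(100r)^{2+2s_c}$, with $r(x)=0$ if there are none. Then $r(x)\le\frac1{100}$. H\"older's inequality gives $\int_{B(x,2r)}\rho(0)\le C\ep r^{2s_c}$. Since $2s_c<N$, iterating \eqref{mass2} with a small fixed $\kappa$ yields
\begin{equation}\label{morrey}
\M(B(x,r))+r^{-2}\A(B(x,r))\le C\ep r^{2s_c}\le C\ep r^d,\qquad r(x)\le r\le1,\ r>0 .
\end{equation}

By Vitali's lemma there are disjoint balls $B(x_i,r_i)$, with $r_i=r(x_i)$ nonincreasing, such that the balls $B(x_i,5r_i)$ cover $\{r(x)>0\}$. Let $\psi_i$ be standard cutoffs equal to $1$ on $B(x_i,5r_i)$ and supported in $B(x_i,6r_i)$. Put $\chi_i=\chi\psi_i\prod_{j<i}(1-\psi_j)$. Balls of comparable radii have bounded overlap, so $|\nabla^n\chi_i|\le Cr_i^{-n}$ for $n\le4$.

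Rescale $B(x_i,24r_i)$ to $B_4$. By \eqref{morrey}, Proposition \ref{local} applies with smallness parameter $C\ep r_i^{2s_c-d}$. With $h_i=(6r_i)^{-1/\sigma}$, it gives
$$\iint\zeta\chi_i(kp_{h_i}-e)\le C\eta\ep r_i^{2+2s_c}\le C\eta\A(B(x_i,r_i)).$$
These errors add up to at most $C\eta\A(B_4)$, and $\sum\chi_i\le\chi$.

It remains to bound the integral of $\chi p-\sum\chi_ip_{h_i}$ at a fixed time. Consider a point $x$ where this function is nonzero and $\ell^{-1/\sigma}<|u|\le(\ell/2)^{-1/\sigma}$, with $\ell\le1$ dyadic. Either $r(x)=0$, or $x\in B(x_i,6r_i)$ and $|u|\le h_i$ for some $i$, in which case $\ell>6r_i$. In both cases \eqref{morrey} and $m\le C\ep$ give $\M(B(x,\ell))\le C\ep\ell^d$. Cover these points by such balls with bounded overlap, apply Lemma \ref{trunc}, and sum over $\ell$. The result is at most $C\ep^{c_1}\int_{B_2}e$.

On $\{C\sqrt m<|u|\le1\}$, Lemma \ref{trunc} on $B_1$, summed over dyadic levels, gives the bound $Cm^{\min\{c_1,\sigma\}}\int_{B_1}e$. Finally, the set $\{|u|\le C\sqrt m\}$ contributes at most $Cm^{1+\sigma}$. Integrating against $\zeta$ and taking $\ep$ small completes the proof.
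\end{proof}

\section{Control of the gradient at good scales}\label{sec4}
Let $\mathcal Z=N^{-1/2}\mathbb Z^N$, and let $(\psi_z)_{z\in\mathcal Z}$ be a partition of unity by translates of a function in $C_c^\infty(B_1)$. We call $f$ \emph{$\ep$-small} if
\begin{equation}\label{small}
\sup_{z\in\mathcal Z,\,|z|\ge10}|z|^{-b/\sigma}\|f\|_{L^{\sigma_c}(B(z,4))}^2\le\ep,\qquad\sum_{z\in\mathcal Z}\langle z\rangle^{-b}\Big(\int_{B(z,4)}|f|^2\Big)^{1+\sigma}\le\ep^{1+\sigma}.
\end{equation}
For a solution $v$ of \eqref{INLS} we now write $\A(T)=\int_0^T(T-t)\K(t)\,dt$.

\begin{lemma}\label{barrier}
There is $C_0\ge1$ such that for each $\theta\in(0,\frac12)$ there is $\ep_0\in(0,1)$ with the following property. If $v(0)$ is $\ep$-small, $E\le\ep$, and $\ep,T,\A(T)\le\ep_0$, then
$$\theta\A(T)\le C_0\big(\A(2\theta T)+\ep\big).$$
\end{lemma}
\begin{proof}
For $|z|\ge10$, the function $|z|^{-b/2\sigma}v(z+x,t)$ is a local solution with $a=|z|^b|z+x|^{-b}$. By \eqref{small} it satisfies the hypothesis of Proposition \ref{summable} if $\ep_0$ is small.

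Let $0\le g\le1$ be the square of a radial $C_c^\infty$ function, with $g=1$ on $B_{11}$ and $|x||\nabla g|+|x|^2|\nabla^2g|\le\eta_0$. Here $\eta_0$ will depend only on $N,\sigma,b$. Apply Proposition \ref{summable} with the cutoffs $(1-g)\psi_z$, multiply by $|z|^{b/\sigma}$ and sum over $z$. We obtain
\begin{equation}\label{ext}
\iint\zeta(1-g)(kp-e)\le C\eta\A(T)+C\ep .
\end{equation}

Let $\phi=\frac12|x|^2g$ and $V=\int\phi\rho\ge0$. By \eqref{mass1}, the mass on the support of $\nabla g$ is at most $C(\ep+\A(T))$. Since $k\le N+b/\sigma$, \eqref{virial} gives
$$V''\le\int g(e-kp)+C_1\eta_0\K+C(\ep+\A(T)),$$
with $C_1$ independent of $g$. By \eqref{energy} and $k>N-d$, we have $\int(kp-e)\ge c_2\K-C\ep$ for some $c_2>0$. We fix $\eta_0=c_2/2C_1$. Combining these bounds with \eqref{tent} and \eqref{ext},
$$\int\zeta\K\,dt\le CV(t_1)+C\ep+C(\eta+\theta T^2)\A(T).$$

Since $|\nabla\phi|^2\le C\phi$, we have $|V'|\le C\sqrt{V\K}$, and so $V(t_1)\le C\ep+Ct_1\int_0^{t_1}\K$. Moreover $t_1\le\theta T$, and
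$$\theta T\int_0^{t_1}\K\le\A(2\theta T),\qquad\theta\A(T)\le\int\zeta\K+\theta T\int_0^{t_1}\K .$$
The lemma follows on taking $\eta$ small compared with $\theta$, and then $\ep_0$ small.
\end{proof}

We now fix an integer $n\ge1$ with $4^{ns_c}\ge16C_0$. Put $2\theta=4^{-n-1}$ and $\Gamma=2C_0/\theta$, so that $\Gamma\le2^{(2+2s_c)n}$, and let $\ep_0$ be given by Lemma \ref{barrier}.

\begin{lemma}\label{trap}
If $\ep$ is small enough, $v(0)$ is $\ep$-small, $E\le\ep$ and $\A(\ep_0)\le\Gamma\ep$, then $\|\nabla v(s)\|_{L^2}\le1$ for all $s\in[-1,1]$ in the interval where $v$ is defined.
\end{lemma}
\begin{proof}
We have $\int_0^{\ep_0/2}\K\le C\ep$, so $\K(s_0)\le C\ep$ for some $s_0\in[0,\ep_0/2]$. Let $\K^*(s)$ be the maximum of $\K$ between $s_0$ and $s$. Then $|\int_0^s\K|\le C\ep+2\K^*(s)$. The continuity equation gives
$$\int_{B(z,1)}\rho(s)\le2\int_{B(z,2)}\rho(0)+C\Big|\int_0^s\!\!\int_{B(z,2)}e\,\Big|.$$
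The H\"older and Sobolev inequalities give $\int_{B(z,1)}p\le C\langle z\rangle^{-b}\|v\|_{H^1(B(z,1))}^{2\sigma+2}$. Summing over $z$ and using \eqref{small} and \eqref{energy},
$$\K(s)\le8\ep+C\big(\ep+\K^*(s)\big)^{1+\sigma}.$$
By continuity, $\K^*(s)\le C\ep\le1$ when $\ep$ is small.
\end{proof}

Fix such an $\ep$, with $\Gamma\ep<\ep_0$. An integer $j$ is \emph{good} for $f$ if $2^{j\frac{2-b}{2\sigma}}f(2^jx)$ is $\ep$-small, and \emph{bad} otherwise.

\begin{prop}\label{count}
Let $v$ be a solution on an interval $I\supset[0,\ep_04^{j^*}]$, where $4^{(1-s_c)j^*}E\le\ep$. Let $h_0$ be an integer that is sufficiently negative, depending only on $v$. Let $\mathcal B$ be the number of integers in $(h_0,j^*]$ that are bad for $v(0)$. Then any $(n+1)(\mathcal B+1)$ consecutive integers in $(h_0,j^*]$ include a $j$ such that
\begin{equation}\label{grad}
\|\nabla v(s)\|_{L^2}\le2^{-(1-s_c)j}\qquad\text{for all }s\in I,\ |s|\le4^j .
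\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal P(j,h)$ be the statement $\A(\ep_04^h)\le\Gamma\ep2^{(2+2s_c)j}$. Since $\A(T)=O(T^2)$ as $T\to0$, $\mathcal P(h_0,h_0)$ holds for very negative $h_0$.

Suppose that $\mathcal P(j,h)$ holds, and that $j'\le j^*$ is good with $j'\ge\max\{j+n,h+n+1\}$. We show $\mathcal P(j',h+n+1)$. Rescale so that $j'=0$. For $T\le\ep_04^{h+n+1}\le\ep_0$ we have
$$\A(2\theta T)\le\Gamma\ep2^{-(2+2s_c)n}\le\ep.$$
By Lemma \ref{barrier}, $\A(T)\le\ep_0$ then implies $\A(T)\le\Gamma\ep<\ep_0$. The claim follows by continuity in $T$.

Put $h_i=h_0+(n+1)i$ and $j_0=h_0$. Let $j_{i+1}$ be the least integer $\ge\max\{j_i+n,h_{i+1}\}$ that is good or exceeds $j^*$. Then $\mathcal P(j_i,h_i)$ holds as long as $j_i\le j^*$. The differences $l_i=j_i-h_i\ge0$ satisfy
$$l_0=0,\qquad l_{i+1}=\max\{l_i-1,0\}+s_i,$$
where $s_i$ is the number of bad integers skipped in choosing $j_{i+1}$. No integer is skipped twice, so $\sum s_i\le\mathcal B$. Hence $l_i>0$ for at most $\mathcal B$ indices $i$.

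The given range contains $\mathcal B+1$ of the numbers $h_i$. One of them, $j=h_i=j_i$, is therefore good and satisfies $\mathcal P(j,j)$. Lemma \ref{trap}, rescaled, gives \eqref{grad}.
\end{proof}

\section{Critical norm concentration}\label{sec5}
In this section $b>0$. Put $\mathfrak a_i=\|f\|_{L^{\sigma_c}(2^i\le|x|<2^{i+1})}$, and fix $\delta\in(0,s_c)$ with $(2\sigma+2)\delta<\min\{b,2-2s_c\}$.

\begin{lemma}\label{envelope}
There is $\ep_3>0$ such that $j$ is good for $f$ whenever $\mathfrak a_i\le\ep_32^{\delta|i-j|}$ for all $i\in\mathbb Z$.
\end{lemma}
\begin{proof}
By scaling let $j=0$. The first condition in \eqref{small} holds because $\delta<b/2\sigma$. In the second, the terms with $|z|\le10$ are controlled by $\int_{B_{14}}|f|^2\le C\sum_{i\le4}2^{2s_ci}\mathfrak a_i^2\le C\ep_3^2$. By H\"older's inequality, the remaining terms with $|z|\sim2^i$ add up to at most
$$C2^{-bi}2^{Ni(1-(2\sigma+2)/\sigma_c)_+}\big(\ep_32^{\delta i}\big)^{2\sigma+2}=C2^{-i\min\{b,2-2s_c\}}\big(\ep_32^{\delta i}\big)^{2\sigma+2}.$$
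This is summable in $i$, and it suffices to take $\ep_3$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\lambda_0$ with $\lambda_0^{2-2s_c}E\le\ep$ and $\ep_0\lambda_0^2\le T^*/2$. Apply Proposition \ref{count} to $v(s)=\overline{u(t-s)}$ on $I=(t-T^*,t]$, with $j^*=\lfloor\log_2\lambda\rfloor$ and $h_0<\log_2\lambda_*(t)$. If \eqref{grad} holds for $j$, then $2^j\le\|\nabla u(t)\|_{L^2}^{-1/(1-s_c)}$. Also $4^j<T^*-t$, because $u$ blows up at $T^*$. So no integer $j>\log_2\lambda_*(t)$ satisfies \eqref{grad}, and therefore
\begin{equation}\label{many}
\log\frac\lambda{\lambda_*(t)}\le C(\mathcal B+1).
\end{equation}

Take $f=v(0)$ and put $\tilde{\mathfrak a}_i=2^{-\delta(i-j^*)_+}\mathfrak a_i$. By Lemma \ref{envelope}, for each bad $j\le j^*$ there is an $i$ with $\tilde{\mathfrak a}_i>\ep_32^{\delta|\min\{i,j^*\}-j|}$. For fixed $i$ there is no such $j$ if $\tilde{\mathfrak a}_i\le\ep_3$. Otherwise there are at most $1+2\delta^{-1}\log_2(\tilde{\mathfrak a}_i/\ep_3)$ of them. Hence
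$$\mathcal B\le C\sum_i\tilde{\mathfrak a}_i^{\sigma_c}\qquad\text{and}\qquad\mathcal B\le C\sum_i\mathfrak a_i^2 .$$
The first sum is comparable to the integral in \eqref{conc}, with $\gamma=\delta\sigma_c$. For the second, use the fractional Sobolev inequality on each annulus and then Hardy's inequality:
$$\sum_i\mathfrak a_i^2\le C\iint\frac{|f(x)-f(y)|^2}{|x-y|^{N+2s_c}}\,dx\,dy+C\int\frac{|f|^2}{|x|^{2s_c}}\,dx\le C\|f\|_{\dot H^{s_c}}^2 .$$
Together with \eqref{many}, this proves \eqref{conc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rates}]
Taking $\lambda=\lambda_0$ in \eqref{conc} gives \eqref{lograte}, since $\lambda_*(t)\le\sqrt{T^*-t}$. Next take $\lambda=(T^*-t)^{(1+2\alpha)/4}$. Then $\log(\lambda/\lambda_*)\ge\frac{1-2\alpha}4|\log(T^*-t)|$, and on $|x|\ge(T^*-t)^\alpha$ the weight in \eqref{conc} is at most $(T^*-t)^{\gamma(1-2\alpha)/4}$. If the first alternative fails, this region contributes at most $1$ to the integral, and the second alternative follows.
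\end{proof}

\section{Solutions with nonpositive energy}\label{sec6}
\begin{proof}[Proof of Theorem \ref{negative}]
Suppose that $u$ is defined on $[0,\infty)$ and $E\le0$. We first check that all large $j$ are good for $u_0$. For $b>0$ this follows from Lemma \ref{envelope}, since $\sum\mathfrak a_i^{\sigma_c}<\infty$. For $b=0$, the rescaled data $f_j$ are bounded in $L^{\sigma_c}$ and tend to $0$ in $L^{\sigma_c}(|x|\ge r)$ for every $r>0$. Hence they also tend to $0$ in $L^2(B_{14})$. Since $2\sigma+2\ge\sigma_c=N\sigma$, both conditions in \eqref{small} hold for large $j$.

Proposition \ref{count} therefore applies to $v=u$ with a fixed $h_0$ and every large $j^*$, and $\mathcal B$ stays bounded as $j^*\to\infty$. Thus $\|\nabla u_0\|_{L^2}\le2^{-(1-s_c)j}$ for arbitrarily large $j$, so $u_0=0$. The same argument applies at every later time, and hence $u\equiv0$.
\end{proof}

\begin{thebibliography}{99}
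\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, \emph{Geom. Funct. Anal.} 29 (2019), 639--658.
\bibitem{BL} R. Bai and B. Li, Finite time/Infinite time blow-up behaviors for the inhomogeneous nonlinear Schr\"odinger equation, \emph{Nonlinear Anal.} 232 (2023), 113266.
\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 35 (1982), 771--831.
\bibitem{CF1} M. Cardoso and L. G. Farah, Blow-up of radial solutions for the intercritical inhomogeneous NLS equation, arXiv:2010.04251.
\bibitem{CF2} M. Cardoso and L. G. Farah, Blow-up solutions of the intercritical inhomogeneous NLS equation: the non-radial case, arXiv:2105.10748.
\bibitem{CFG} M. Cardoso, L. G. Farah and C. M. Guzm\'an, On well-posedness and concentration of blow-up solutions for the intercritical inhomogeneous NLS equation, arXiv:2004.06706.
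\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.
\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016), 1017--1039.
\bibitem{GS} F. Genoud and C. A. Stuart, Schr\"odinger equations with a spatially decaying nonlinearity: existence and stability of standing waves, \emph{Discrete Contin. Dyn. Syst.} 21 (2008), 137--186.
\bibitem{LY} B. Liu and B. Yang, Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$, arXiv:2612.14554.
\bibitem{MR} F. Merle and P. Rapha\"el, Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations, \emph{Amer. J. Math.} 130 (2008), 945--978.
\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, \emph{Geom. Funct. Anal.} 20 (2010), 1028--1071.
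\bibitem{Y} B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation, arXiv:2611.40675.
\end{thebibliography}
\end{document}
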